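\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\aph}{\alpha_{\rm ph}}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gS}{\mathfrak S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\rd}{\rho_{\rm d}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Limiting charge]{The limiting charge of a supercritical nucleus in Dirac's polarized vacuum}
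\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the Dirac sea screens a nucleus of charge $Z$ and radius $R\geq0$ in the reduced Bogoliubov-Dirac-Fock model. The physical coupling constant $\aph$ tends to zero while $Z\aph$ stays bounded, with no smallness condition, and the radius and the inverse cut-off may be exponentially small in $1/\aph$. We prove that the charge seen at each scale solves an explicit renormalization group equation, and we obtain a closed formula for the charge seen at infinity. For small enough nuclei this charge is at most $(1+o(1))/\aph$, for every value of $Z\aph$. This establishes, in the weak coupling limit of the model, the limiting charge `137' predicted by G\"artner, M\"uller, Reinhardt and Greiner, together with its correction by the running of the coupling constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
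\tableofcontents

\section{Introduction and main result}

The Dirac operator of a point nucleus has no distinguished self-adjoint realization once the charge $Z$ exceeds $1/\alpha\simeq137$. It has long been expected that Quantum Electrodynamics (QED) avoids this difficulty because the vacuum screens the excess charge. In this paper we prove that such a screening takes place, and we compute it, in the weak coupling limit of the reduced Bogoliubov-Dirac-Fock (rBDF) model \cite{HLS1,HLS2,GLS1,GLS2}.

We first recall the physical picture. When the radius $R$ of a nucleus with $Z\alpha>1$ shrinks, more and more eigenvalues cross the spectral gap \cite{ZP,GMR}. The corresponding states are filled and form a cloud of vacuum electrons. G\"artner, M\"uller, Reinhardt and Greiner \cite{GMRG} (see also \cite{GHMG}) argued that, as $R\to0$, this cloud brings the total charge down to the \emph{limiting charge} $137$. Thomas-Fermi descriptions of the cloud are discussed in \cite{MR,KSZ}. For the analogous problem in graphene, Shytov, Katsnelson and Levitov \cite{SKL} proposed a flow equation for the charge inside a given radius. The same picture was later used for Wilson lines in four-dimensional QED \cite{ACKMR}. All these arguments are heuristic or numerical, and a proof has to overcome two obstacles.
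\begin{itemize}
\item Each dyadic scale carries a bounded number of electrons. Removing a charge of order $1/\alpha$ therefore takes about $1/\alpha$ scales, that is, $R\sim e^{-c/\alpha}$. The energy is dominated by the smallest scale and says little about the others.
\item On such a range the coupling constant changes by a factor of order one. Charge renormalization is part of the leading order, and the ultraviolet cut-off cannot be removed because of the Landau pole.
\end{itemize}

Let us describe the model. We take $\hbar=c=m=1$. The free Dirac operator is $D^0=\boldsymbol\alpha\cdot p+\beta$ with $p=-i\nabla$, and $P^0_\pm$ are its positive and negative spectral projectors. We denote by $\Pi$ the projector $\one(|p|\leq\Lambda)$ and by $\gH_\Lambda$ its range in $L^2(\R^3,\C^4)$. We fix a radial probability density $\nu_1\in L^1(\R^3)$ and a chemical potential $\mu\in(-1,1)$. The nucleus is
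$$\nu=ZR^{-3}\nu_1(\cdot/R)\quad\text{if }0<R\leq1,\qquad \nu=Z\delta_0\quad\text{if }R=0.$$
With the convention $\widehat f(k)=\int f(x)e^{-ik\cdot x}dx$, only the modes $|k|\leq2\Lambda$ of $\nu$ act on $\gH_\Lambda$. We thus define $\nu_\Lambda$ by $\widehat{\nu_\Lambda}=\widehat\nu\,\one(|k|\leq2\Lambda)$. This function belongs to the space $\cC$ of densities of finite Coulomb energy $\|f\|_\cC^2=\iint f(x)f(y)|x-y|^{-1}$, even when $R=0$.

The polarized vacuum is an operator $P=P^0_-+Q$ on $\gH_\Lambda$ such that
\begin{equation}\label{scf}
\begin{cases}
\one(D<\mu)\leq P\leq\one(D\leq\mu),\\
D=\Pi(D^0-V)\Pi,\qquad V=\alpha(\nu_\Lambda-\rho_Q)*|x|^{-1},
\end{cases}
\end{equation}
where $\rho_Q(x)=\tr_{\C^4}Q(x,x)$ and $\alpha$ is the bare coupling constant. We write $Q_{\pm\pm}=P^0_\pm QP^0_\pm$. Solutions are always required to satisfy $Q\in\gS_2$ (Hilbert-Schmidt) and $Q_{\pm\pm}\in\gS_1$ (trace-class). The net number of electrons is then
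$$N=\tr_{P^0_-}Q:=\tr Q_{++}+\tr Q_{--}.$$

\begin{thm}[Existence of the polarized vacuum \cite{HLS2,GLS1}, see also \cite{GLS2}]\label{thm:ex}
For all $\alpha,\Lambda>0$, Equation \eqref{scf} has solutions. They are the minimizers of
\begin{equation}\label{energy}
\tr_{P^0_-}\big((D^0-\mu)Q\big)+\frac\alpha2\|\rho_Q-\nu_\Lambda\|_\cC^2
\end{equation}
on the convex set of all $Q\in\gS_2$ with $Q_{\pm\pm}\in\gS_1$ and $0\leq P^0_-+Q\leq1$. The density $\rho_Q\in\cC$ is the same for all of them.
\end{thm}

For $\nu\in L^1\cap\cC$, it is shown in \cite{GLS1} that $\alpha\int(\nu-\rho_Q)=\aph(Z-N)$, where
$$\aph=Z_3\alpha,\qquad Z_3=\frac1{1+\alpha B_\Lambda}=1-\aph B_\Lambda,\qquad B_\Lambda=\frac2{3\pi}\log\Lambda+O(1).$$
Hence $\aph$ is the physical coupling constant, and $Z-N$ is the charge measured far from the nucleus.

Little is known about $N$ for strong sources. It vanishes for $\mu=0$ when $\alpha\|\nu\|_\cC$ is small \cite{HLS2}, which here means $Z\alpha\lesssim\sqrt R$. The estimates of \cite{GLS1} on the admissible charges also require a weak source. Sabin proved that strong sources of a fixed shape create pairs \cite{Sab1}, and he studied the effect of weak interactions on this process \cite{Sab2}. To our knowledge, no rigorous result describes the self-consistent screening of a shrinking nucleus in this model.

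Our starting point is the idea introduced by Gravejat, Lewin and S\'er\'e in \cite{GLS2}. One lets $\aph\to0$ with $Z_3$ bounded below, so that $\Lambda$ may be exponentially large. One then keeps the logarithmic linear response exactly and estimates the rest uniformly in $\Lambda$. In \cite{GLS2} this yields the perturbation series of a fixed weak source. We observe that the same regime contains just as many scales as are needed to screen a supercritical nucleus.

To state the result, we introduce the odd continuous function
\begin{equation}\label{psi}
\psi(u)=u+6\sgn(u)\sum_{\kappa\geq1}\kappa\sqrt{(u^2-\kappa^2)_+}\,,
\end{equation}
and the odd $C^1$ function $G$ given for $u>0$ by $G(u)=\exp\int_1^u dv/\psi(v)$. It is increasing, with $G(u)=u$ on $[-1,1]$. Since $\psi(u)\sim2u^3$ at infinity, $G$ has a \emph{finite} limit $G_\infty$. Numerically $G_\infty\simeq1.24$. The renormalization constant at the scale of the nucleus is
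$$Z_R:=\max\Big\{Z_3\,,\;1-\frac{2}{3\pi}\aph\log\frac1R\Big\}\in[Z_3,1].$$

\begin{thm}[Screening of a nucleus]\label{thm:main}
Let $0<\eps_0<1$. As $\aph\to0$, we have
\begin{equation}\label{main}
\boxed{\aph(Z-N)=G^{-1}\Big(Z_R\,G\Big(\frac{\aph Z}{Z_R}\Big)\Big)+o(1)}
\end{equation}
uniformly with respect to $0\leq \aph Z\leq1/\eps_0$, to $0\leq R\leq1$, to $\Lambda\geq1$ such that $Z_3\geq\eps_0$, and to the solution of \eqref{scf}.
\end{thm}

Since $G<G_\infty$ and $G$ is the identity on $[0,1]$, the following is immediate.

\begin{corollary}[Limiting charge]\label{cor}
If in addition $Z_R\leq1/G_\infty$, then
$$\aph(Z-N)=Z_R\,G(\aph Z/Z_R)+o(1)\leq G_\infty Z_R+o(1)\leq1+o(1).$$
\end{corollary}

The condition $Z_R\leq1/G_\infty$ means that $\aph\log(1/R)$ and $\aph\log\Lambda$ both exceed a universal constant, close to $0.9$. It is sharp: for a fixed $Z_R>1/G_\infty$, the main term of \eqref{main} exceeds $1$ when $\aph Z$ is large.

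Formula \eqref{main} also corrects the prediction of \cite{GMRG}. For $\aph Z>1$, the observed charge does not stop at $1/\aph$ when $Z_R$ decreases. It goes below this value, because the cloud ends where the charge is critical for the \emph{running} coupling constant. For a point nucleus with $Z_3\leq1/G_\infty$, the result takes the simple form $\alpha(Z-N)=G(\alpha Z)+o(1)$.

\begin{remark}
The main term in \eqref{main} depends neither on $\mu$ nor on $\nu_1$. For $R\geq1/\Lambda$ it is also independent of $Z_3$, up to $o(1)$. The renormalizability found in \cite{GLS2} thus persists for this nonperturbative quantity.
\end{remark}

\begin{remark}
When $Z_R<1$, the main term is smaller than $\aph Z$ if and only if $\aph Z>Z_R$. A cloud of order $1/\aph$ electrons therefore appears at the charge $Z_R/\aph$.
\end{remark}

\begin{remark}
The theorem is asymptotic and we give no rate of convergence. The bound in Corollary \ref{cor} does not depend on $\aph Z$, but the term $o(1)$ is only shown to be uniform for bounded $\aph Z$. The exchange term and the thresholds $\mu=\pm1$ are not treated.
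\end{remark}

The proof does not expand in powers of $V$. It relies on a Hilbert-Schmidt estimate, valid for fields of any strength, which shows that there are $O(1/\aph)$ electrons and positrons. Apart from the Uehling term, the off-diagonal part of $Q$ then contributes only $O(\aph^{-1/2})$ to the charge at each scale. Next, we show that the net number of particles with momenta above a given threshold is an index, up to $o(1/\aph)$, and we compute this index by a Szeg\H o-type argument. All this is done under an a priori bound on $V$. The limiting equation improves the bound, which we then remove by continuity in $Z$.

In Section \ref{sec:run} we introduce the running charge and state Theorem \ref{thm:flow}, which describes the cloud at every scale. Section \ref{sec:prelim} contains estimates for a given potential. Section \ref{sec:cond} treats the nonlinear problem under the a priori bound, and Section \ref{sec:end} completes the proofs of Theorems \ref{thm:main} and \ref{thm:flow}. Two computations are postponed to Appendices \ref{app:split} and \ref{app:coul}.

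\section{The running charge}\label{sec:run}

From now on we write $h=\aph$, $b=2/(3\pi)$ and $E(p)=(1+|p|^2)^{1/2}$. Kernels of operators are taken in momentum space, so that $V$ has the kernel $(2\pi)^{-3}\widehat V(p-q)$. We measure scales with
$$s=\arsinh|k|,\qquad L=\arsinh\Lambda,$$
and we write $f[s]$ for the value of a radial function $f$ at $|k|=\sinh s$.

\subsection{The renormalized equation}

By Theorem \ref{thm:ex}, $V$ is radial. Averaging $P$ over rotations gives another solution and does not change
$$n(a):=\tr\big(\one(|p|>a)(Q_{++}+Q_{--})\big),\qquad a\geq0.$$
We may thus assume that the density $\rd\in L^1(\R^3)$ of $Q_{++}+Q_{--}$ is radial. Note that $n(0)=N$ and that $n(a)=0$ for $a\geq\Lambda$.

To a real radial potential $W$ we associate
$$u_W(k)=\frac{|k|^2\widehat W(k)}{4\pi},$$
which equals the constant $\zeta$ for $W=\zeta/|x|$. The \emph{running charge} is $u:=u_V=\alpha(\widehat{\nu_\Lambda}-\widehat{\rho_Q})$. It vanishes for $|k|>2\Lambda$.

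We have $\widehat{\rho_Q}(k)=\int\tr_{\C^4}Q(p+k,p)\,dp$. The relation $[D,P]=0$ reads
$$[D^0,Q]=[\Pi V\Pi,P^0_-]+[\Pi V\Pi,Q].$$
On the two off-diagonal blocks of $Q$, the commutator with $D^0$ multiplies the kernel by $\pm(E(p)+E(q))$. Solving for these blocks, we find
\begin{equation}\label{dec}
\widehat{\rho_Q}(k)=\widehat{\rd}(k)+B_\Lambda(k)u(k)+r(k),
\end{equation}
where
\begin{gather}
r(k)=\int\tr_{\C^4}\Big(f_k(p)\,[\Pi V\Pi,Q](p+k,p)\Big)dp,\qquad f_k(p)=\frac{P^0_-(p)-P^0_-(p+k)}{E(p)+E(p+k)},\label{r}\\
B_\Lambda(k)=\frac1{2\pi^2|k|^2}\int_{|p|,|p+k|\leq\Lambda}\frac{\tr_{\C^4}\big(P^0_-(p)-P^0_-(p+k)\big)^2}{E(p)+E(p+k)}\,dp\geq0.\nonumber
\end{gather}
This is the linear response function of \cite{HLS1,GLS2}, and $B_\Lambda=B_\Lambda(0)$. By \cite[Appendices A and B]{GLS2}, we have $B_\Lambda-B_\Lambda(k)=bs+O(1)$ uniformly for $\Lambda\geq1$ and $|k|\leq2\Lambda$. As in \cite{GLS2}, we move the linear response to the left side and obtain, for $|k|\leq2\Lambda$,
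\begin{equation}\label{ren}
\boxed{u(k)=\alpha(k)\big(\widehat\nu(k)-\widehat{\rd}(k)-r(k)\big).}
\end{equation}
The running coupling constant satisfies
\begin{equation}\label{alphak}
\alpha(k):=\frac{\alpha}{1+\alpha B_\Lambda(k)}=\frac{h}{1-bhs+O(h)},\qquad 0<\alpha(k)\leq\frac h{Z_3}.
\end{equation}

\subsection{The flow equation}

We call \emph{admissible} a sequence of solutions whose parameters satisfy the constraints of Theorem \ref{thm:main}, with
$$h\to0,\qquad hZ\to z,\qquad Z_3\to1-b\tau_\Lambda,\qquad Z_R\to1-b\tau_R.$$
The index of the sequence is omitted. We have $0\leq\tau_R\leq\tau_\Lambda<1/b$, $hL\to\tau_\Lambda$ and $\min\{h\log(1/R),\tau_\Lambda\}\to\tau_R$. We set
$$\gamma(u)=b\big(\psi(u)-u\big)=\frac4\pi\sgn(u)\sum_{\kappa\geq1}\kappa\sqrt{(u^2-\kappa^2)_+}\,.$$

\begin{thm}[Flow of the running charge]\label{thm:flow}
Along an admissible sequence, the function $\tau\mapsto u[\tau/h]$ converges in $L^2(\R_+)$ to the function $u_\infty$ which vanishes for $\tau>\tau_R$ and is given on $[0,\tau_R]$ by
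\begin{equation}\label{uinf}
(1-b\tau)\,G\big(u_\infty(\tau)\big)=(1-b\tau_R)\,G\Big(\frac z{1-b\tau_R}\Big).
\end{equation}
Moreover $h\,n[\tau/h]$ converges uniformly on $\R_+$ to $\int_\tau^\infty\gamma(u_\infty)$. This integral equals $z-(1-b\tau)u_\infty(\tau)$ on $[0,\tau_R]$.
\end{thm}

Equation \eqref{uinf} is the integrated form of
$$(1-b\tau)\,u_\infty'=b\,u_\infty+\gamma(u_\infty).$$
The first term on the right is the Uehling polarization. The second one is the number of vacuum electrons per unit logarithmic scale. It is the three-dimensional counterpart of the expression proposed for graphene in \cite{SKL}.

\section{Some preliminary results}\label{sec:prelim}

\subsubsection*{Notation}
For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert-Schmidt norm. For radial functions of $k$ we use the norms
$$\cN(f)^2=\int_0^\infty|f[s]|^2ds,\qquad\cM(f)^2=\sup_{t\geq0}\int_t^{t+1}|f[s]|^2ds,$$
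and we note that $ds$ corresponds to $dk/(4\pi|k|^2E(k))$. For an interval $I\subset\R_+$, $\one_I$ is the projector onto the momenta with $\arsinh|p|\in I$. Constants may depend on $\mu$ and $\eps_0$, but never on $h$, $\Lambda$, $R$ or $Z$.

Summing over unit intervals in $s$ gives, for $a>0$,
\begin{equation}\label{basic}
\int_{|k|\leq a}|\widehat W|\leq C\cM(u_W)(a+\sqrt a),\qquad\int_{|k|\geq a}|\widehat W|^2\leq C\cM(u_W)^2\frac{E(a)}{a^2}.
\end{equation}
Comparing the unit vectors $(p,1)/E(p)$ and $(q,1)/E(q)$ gives
\begin{equation}\label{proj}
|P^0_\pm(p)P^0_\mp(q)|\leq|P^0_-(p)-P^0_-(q)|\leq\frac{C|p-q|}{E(p)+E(q)}.
\end{equation}

\subsection{A splitting of the potential}

Fix a smooth function $0\leq\chi\leq1$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<\eps\leq1/4$, we write $E^{-1}W=K_\eps[W]+K'_\eps[W]$, where
$$K_\eps[W](p,q)=\frac{\widehat W(p-q)}{(2\pi)^3E(p)}\,\chi\Big(\frac{|p-q|}{\eps E(p)}\Big).$$

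\begin{prop}\label{prop:split}
Let $\cM=\cM(u_W)$ and $\cN=\cN(u_W)$ be finite. For all intervals $I$ and all $a\geq0$, we have
\begin{gather}
\|K'_\eps\|\leq C\sqrt\eps\,\cM,\qquad\|P^0_\pm K'_\eps P^0_\mp\|_2\leq C(\sqrt\eps\,\cN+\cM),\label{Ka}\\
\|K_\eps\|_2\leq C_\eps\cN,\qquad\|\one_IK_\eps\|_2\leq C_\eps\cM|I|^{1/2},\label{Kb}\\
\|\one(|p|\leq a)K_\eps\one(|p|>a)\|_2\leq C_\eps\cM.\label{Kc}
\end{gather}
\end{prop}

The proof is given in Appendix \ref{app:split}.

\subsection{The number of pairs}

Let $\theta=\one(a<|p|\leq\Lambda)$ with $0\leq a<\Lambda$. On $\theta\gH_\Lambda$, consider $H=\theta(D^0-V)\theta$ and any operator $P$ with $\one(H<\mu)\leq P\leq\one(H\leq\mu)$. We set
$$Y_+=P^0_+P^{1/2},\qquad Y_-=P^0_-(1-P)^{1/2}.$$
For $a=0$ and a solution of \eqref{scf}, we have $Q_{\pm\pm}=\pm Y_\pm Y_\pm^*$. Since $P^2\leq P$, we also have $Q^2\leq Q_{++}-Q_{--}$. Therefore
\begin{equation}\label{QY}
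\|Q\|_2^2\leq\|Y_+\|_2^2+\|Y_-\|_2^2,\qquad\|\rd\|_{L^1}\leq\|Y_+\|_2^2+\|Y_-\|_2^2.
\end{equation}

We identify a Hilbert-Schmidt operator $X:\theta\gH_\Lambda\to L^2(\R^3,\C^4)$ with a square-integrable function $p\mapsto X(p)\in\gS_2(\theta\gH_\Lambda,\C^4)$. With $H_-=\min(H,\mu)$, we define
$$(\Phi X)(p)=\theta(p)P^0_+(p)X(p)\Psi(p),\qquad\Psi(p)=E(p)\big(E(p)-H_-\big)^{-1}.$$
As $E-\mu\geq(1-|\mu|)E$, we have $\|\Psi(p)\|\leq(1-|\mu|)^{-1}$ and $\|\nabla\Psi(p)\|\leq C/E(p)$. In particular $\Phi$ is bounded on $\gS_2$, and it commutes with the projectors $\one_I$.

\begin{prop}[Number of pairs]\label{prop:pairs}
Assume that $\cM(u)\leq M$. Then $Y_\pm\in\gS_2$ and, for all $0<\eps\leq1/4$,
\begin{gather}
\|Y_\pm\|_2\leq C_M\big(1+\cN(u)\big),\label{Y1}\\
\big\|Y_+-\Phi\big(K_\eps[V]P^{1/2}\big)\big\|_2\leq C_M\big(1+\sqrt\eps\,\cN(u)\big).\label{Y2}
\end{gather}
The analogue of \eqref{Y2} for $Y_-$ is obtained by replacing $(D^0,V,P,\mu)$ with $(-D^0,-V,1-P,-\mu)$.
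\end{prop}

\begin{proof}
It suffices to consider $Y_+$. As in the Davis-Kahan theory \cite{DK}, we use a Sylvester equation. Since $P^{1/2}H=P^{1/2}H_-$, we have $EY_+-Y_+H_-=\theta P^0_+VP^{1/2}$. We insert $V=E(K_\eps+K'_\eps)$ and $P^{1/2}=Y_++P^0_-P^{1/2}$. This shows that $X=Y_+$ solves
\begin{equation}\label{sylv}
EX-XH_-=E\theta P^0_+(X_0+K'_\eps X),\qquad X_0:=K_\eps P^{1/2}+P^0_+K'_\eps P^0_-P^{1/2}.
\end{equation}
By Proposition \ref{prop:split}, $\|X_0\|_2\leq C_\eps\cN(u)+CM$. For $X\in\gS_2$ with range in $\theta P^0_+\gH_\Lambda$, \eqref{sylv} is equivalent to $X=\Phi(X_0+K'_\eps X)$.

Choose $\eps$, depending only on $M$ and $\mu$, so that $\|K'_\eps\|\leq(1-|\mu|)/2$. The contraction principle gives a solution $X\in\gS_2$ with $\|X\|_2\leq C\|X_0\|_2$. The bounded operator $X'=Y_+-X$ then satisfies
$$E(1-\theta P^0_+K'_\eps)X'=X'H_-.$$
For $t\leq\mu$ we have $\|E(E-t)^{-1}\|\,\|K'_\eps\|\leq1/2$. Hence the bounded operator $E(1-\theta P^0_+K'_\eps)$ on $\theta P^0_+\gH_\Lambda$ has no spectrum in $(-\infty,\mu]$, which contains that of $H_-$. Rosenblum's theorem \cite{Ros} says that a homogeneous Sylvester equation whose bounded coefficients have disjoint spectra has only the zero solution. So $Y_+=X$, and \eqref{Y1} follows.

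Now that $Y_+\in\gS_2$, the identity $Y_+=\Phi(X_0+K'_\eps Y_+)$ holds for every $\eps$. With \eqref{Ka} and \eqref{Y1}, it gives \eqref{Y2}.
\end{proof}

\subsection{The off-diagonal remainder}

\begin{prop}\label{prop:r}
The function \eqref{r} satisfies $\cM(r)\leq C\cM(u)\|Q\|_2$.
\end{prop}

\begin{proof}
By \eqref{proj}, $|f_k(p)|\leq C|k|(E(p)+E(k))^{-2}$, so that $\|f_k\|_{L^2}^2\leq C|k|^2/E(k)$. Fix $t\geq0$ and $a=e^t$. On the shell $\Sigma=\{t\leq s\leq t+1\}$, $E(k)$ is comparable to $a$. Split $V=V_<+V_>$ at the frequency $a$, and $r=r_<+r_>$ accordingly. By \eqref{basic}, $\|V_<\|_{L^\infty}\leq Ca\cM(u)$ and $\|\widehat{V_>}\|_{L^2}\leq Ca^{-1/2}\cM(u)$.

The Cauchy-Schwarz inequality in the two momentum variables gives, on $\Sigma$,
$$|r_>(k)|\leq C\|f_k\|_{L^2}\|\widehat{V_>}\|_{L^2}\|Q\|_2\leq C\cM(u)\|Q\|_2.$$
The same inequality in the variable $p$ alone gives
$$\int_\Sigma\frac{|r_<(k)|^2}{|k|^2E(k)}\,dk\leq\frac C{a^2}\big\|[\Pi V_<\Pi,Q]\big\|_2^2\leq C\cM(u)^2\|Q\|_2^2.\qedhere$$
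\end{proof}

\subsection{The index}\label{sec:ind}

Let $S$ be bounded, self-adjoint and invertible, and let $F_0=\one(S<0)$. If $\cT$ is self-adjoint with $\cT-S$ compact, we set $F=\one(\cT<0)$ and
$$\ind\cT=\dim(\Ran F\cap\ker F_0)-\dim(\ker F\cap\Ran F_0).$$
Along a norm-continuous path of such pairs $(S,\cT)$ with $F_0$ fixed, the index changes by the net number of eigenvalues that become negative. We refer to \cite{ASS,Push} for this notion, and we use the following standard consequences.
\begin{enumerate}
\item[(I1)] The index is additive on direct sums and invariant under a unitary conjugation of the pair. Also $\ind(J\cT J)=\ind\cT$ if $J>0$ is bounded, invertible and commutes with $S$. Indeed, the dimension of the kernel is constant along $J^t\cT J^t$.
\item[(I2)] If $S^2=1$ and $\cT-\cT'$ is the sum of two self-adjoint operators, one of norm at most $\eta<1$ and one of rank at most $d$, then
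$$\ind(\cT'+\eta)-d\leq\ind\cT\leq\ind(\cT'-\eta)+d.$$
\item[(I3)] (Birman-Schwinger principle.) Let $A\geq0$ be compact. Then $\ind(S-A)$ is the number of eigenvalues $>1$ of $A^{1/2}S^{-1}A^{1/2}$, and $-\ind(S+A)$ is the number of its eigenvalues $\leq-1$.
\end{enumerate}
We also use \cite[Lemmas 1 and 2]{HLS1}:
\begin{enumerate}
\item[(I4)] Assume that $F-F_0\in\gS_2$. A Hilbert-Schmidt operator has trace-class diagonal blocks with respect to $F$ if and only if it does with respect to $F_0$, and then the generalized traces $\tr_F$ and $\tr_{F_0}$ agree. Moreover $\tr_{F_0}(F-F_0)=\ind\cT$.
\end{enumerate}

The function $\gamma$ comes from the following count for the massless Coulomb problem, proved in Appendix \ref{app:coul}. Let $S_0=\boldsymbol\alpha\cdot p/|p|$.

\begin{prop}\label{prop:coul}
Let $A$ be the compression of $|p|^{-1/2}|x|^{-1}|p|^{-1/2}$ to the momenta $e^t<|p|\leq e^{t+\ell}$. Then $A$ is compact, $0\leq A\leq\pi/2$, and the spectrum of $A^{1/2}S_0A^{1/2}$ is symmetric and independent of $t$. For $\zeta>0$, the number of its eigenvalues larger than $1/\zeta$ is $\ell\gamma(\zeta)+o(\ell)$ as $\ell\to\infty$.
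\end{prop}

\section{The flow equation under an a priori bound}\label{sec:cond}

The purpose of this section is to prove the following statement.

\begin{prop}\label{prop:cond}
Consider an admissible sequence such that $\cM(u)\leq M$ for some constant $M$. Then the conclusions of Theorem \ref{thm:flow} hold, and $\limsup\cM(u)\leq2/\eps_0^2$.
\end{prop}

We fix such a sequence, and constants may now depend on $M$. Since $u[s]=0$ for $s>L+1$, we have $\cN(u)^2\leq C/h$. Propositions \ref{prop:pairs} and \ref{prop:r}, together with \eqref{QY}, yield
\begin{equation}\label{apriori}
\|Y_\pm\|_2\leq Ch^{-1/2},\qquad\|\rd\|_{L^1}\leq C/h,\qquad\cM(r)\leq Ch^{-1/2}.
\end{equation}
The proof rests on four lemmas. The last three concern the subsequence given by the first.

\begin{lemma}[Compactness]\label{lem:comp}
Along a subsequence, $h\widehat\rd[\tau/h]$ converges for almost every $\tau\in(0,\tau_\Lambda)$ to a bounded function $g_0(\tau)$. Furthermore $u[\cdot/h]$ converges in $L^2(\R_+)$ to the bounded function $v$ which vanishes for $\tau>\tau_\Lambda$ and satisfies
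\begin{equation}\label{v}
(1-b\tau)v(\tau)=z\,\one(\tau<\tau_R)-g_0(\tau)\qquad\text{on }(0,\tau_\Lambda).
\end{equation}
\end{lemma}

The next lemma expresses that the particles of momentum $|p|$ sit at a distance of order $1/|p|$ from the nucleus.

\begin{lemma}[Localization]\label{lem:loc}
We have $\sup_k|\widehat\rd(k)-n(|k|)|=o(1/h)$ and
\begin{equation}\label{equi}
\lim_{\delta\to0}\;\limsup_{h\to0}\;\sup_{|s-s'|\leq\delta/h}h\,\big|n[s]-n[s']\big|=0.
\end{equation}
\end{lemma}

For a fixed $\tau\in(0,\tau_\Lambda)$, we set
$$a=\sinh(\tau/h),\qquad\lambda=E(a)\to\infty,\qquad\theta=\one(a<|p|\leq\Lambda),\qquad H=\theta D\theta.$$
The operator $\theta V\theta$ is compact, because $V\in L^6$. For $|e|\leq\lambda/2$, we can thus define $\ind(H-e)$ on $\theta\gH_\Lambda$, relative to $\theta(D^0-e)$.

\begin{lemma}[Asymptotics of the index]\label{lem:weyl}
For any sequence of real numbers $e$ with $|e|\leq\lambda/2$, we have $h\ind(H-e)\to\int_\tau^{\tau_\Lambda}\gamma(v)$.
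\end{lemma}

\begin{lemma}[The charge is an index]\label{lem:ind}
We have $n(a)=\ind(H-\mu)+o(1/h)$.
\end{lemma}

We first explain how these lemmas give the flow equation.

\begin{proof}[Proof of Proposition \ref{prop:cond}]
Let $g(\tau)=\int_\tau^\infty\gamma(v)$. By Lemmas \ref{lem:weyl} and \ref{lem:ind}, $hn[\tau/h]\to g(\tau)$ for each $\tau\in(0,\tau_\Lambda)$. The convergence is uniform on $\R_+$, by \eqref{equi} and since $n[s]=0$ for $s\geq L$. Lemma \ref{lem:loc} then shows that $g_0=g$ almost everywhere. By \eqref{v}, we may take $v$ and $g$ to be $C^1$ on $(0,\tau_R)$ and on $(\tau_R,\tau_\Lambda)$.

On $(\tau_R,\tau_\Lambda)$, we have $g'=\gamma\big(g/(1-b\tau)\big)$, hence $(g^2)'\geq0$. As $g(\tau_\Lambda)=0$, both $g$ and $v$ vanish there.

On $(0,\tau_R)$, differentiating \eqref{v} gives $(1-b\tau)v'=b\psi(v)$, and $v$ tends to $z/(1-b\tau_R)$ at $\tau_R$. Since $G'\psi=G$, the function $(1-b\tau)G(v)$ is constant. Thus $v=u_\infty$. In particular $v\geq0$, so that $0\leq g\leq z$.

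Finally, \eqref{ren}, \eqref{alphak}, \eqref{apriori} and Lemma \ref{lem:loc} give
$$\cM(u)\leq\frac h{\eps_0}\Big(Z+\sup|\widehat\rd|+\cM(r)\Big)\leq\frac{2z}{\eps_0}+o(1)\leq\frac2{\eps_0^2}+o(1).$$
The argument applies to every subsequence and the limits are always the same. The conclusions therefore hold for the whole sequence.
\end{proof}

We now prove the four lemmas.

\begin{proof}[Proof of Lemma \ref{lem:comp}]
Push the measures $h\rd\,dx$ and $h|\rd|\,dx$ forward to $[0,\tau_\Lambda+1]$ by the map
$$x\mapsto\tau(x)=\min\big\{\tau_\Lambda+1,\ (h\log(1/|x|))_+\big\}.$$
By \eqref{apriori}, along a subsequence the images converge weakly to finite measures $m$ and $m'$. As $\rd$ is radial,
$$\widehat\rd(k)=\int\frac{\sin(|k||x|)}{|k||x|}\,\rd(x)\,dx.$$
Take $|k|=\sinh(\tau/h)$ with $0<\tau<\tau_\Lambda$, and let $\delta>0$. The quotient tends to $1$ uniformly on $\{\tau(x)\geq\tau+\delta\}$, and to $0$ uniformly on $\{\tau(x)\leq\tau-\delta\}$. If $\tau$ is not an atom of $m'$, it follows that $h\widehat\rd[\tau/h]\to g_0(\tau):=m((\tau,\tau_\Lambda+1])$.

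Next, $\widehat\nu(k)=Z\widehat{\nu_1}(Rk)$, where $\widehat{\nu_1}$ is continuous, equals $1$ at the origin and tends to $0$ at infinity. So $h\widehat\nu[\tau/h]\to z\one(\tau<\tau_R)$ almost everywhere on $(0,\tau_\Lambda)$. By \eqref{alphak}, $\alpha[\tau/h]/h\to(1-b\tau)^{-1}$. These three sequences of functions are uniformly bounded, and $hr[\cdot/h]\to0$ in $L^2(\R_+)$ by \eqref{apriori}. We conclude from \eqref{ren} by dominated convergence, using that $hL\to\tau_\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
We write $Y=Y_+$, with $a=0$ in Proposition \ref{prop:pairs}. The operator $Y_-$ is treated in the same way.

\smallskip\noindent\textbf{Step 1.} \emph{Thin shells.} By \eqref{Y2} and \eqref{Kb}, for every interval $I$ and every $\eps$,
\begin{equation}\label{shell}
\|\one_IY\|_2^2\leq C_\eps|I|+C\eps/h+C.
\end{equation}
This proves \eqref{equi}. It also shows that $\|\one_IY\|_2=o(h^{-1/2})$, uniformly over the intervals of bounded length.

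\smallskip\noindent\textbf{Step 2.} \emph{For each $\eta>0$, there are operators $Y^\sharp$ such that, for small $h$,}
\begin{equation}\label{sharp}
\|Y-Y^\sharp\|_2\leq\eta h^{-1/2},\qquad\|E\,\nabla_pY^\sharp\|_2\leq C_\eta h^{-1/2}.
\end{equation}
For a real function $w\in C_c^\infty(0,\tau_\Lambda)$, define $W$ by $u_W[s]=w(hs)$, and let $Y^\sharp=\Phi(K_\eps[W]P^{1/2})$. (We take $w=0$ if $\tau_\Lambda=0$.) By Lemma \ref{lem:comp}, $h\,\cN(u-u_W)^2\to\|v-w\|_{L^2}^2$. Hence \eqref{Y2} and \eqref{Kb} give
$$\limsup\,h^{1/2}\|Y-Y^\sharp\|_2\leq C\sqrt\eps+C_\eps\|v-w\|_{L^2}.$$
We obtain the first bound by choosing $\eps$ and then $w$.

The support of $w$ lies in $(0,\tau')$ for some $\tau'<\tau_\Lambda$. Thus $K_\eps[W](p,\cdot)$ vanishes when $\eps E(p)\geq\sinh(\tau'/h)$. For small $h$, the sharp cut-off in the definition of $\Phi$ therefore plays no role. The matrices $E(p)\nabla P^0_+(p)$ and the operators $E(p)\nabla\Psi(p)$ are uniformly bounded. With $l=p-q$, the kernels $K_\eps[W]$ and $E(p)\nabla_pK_\eps[W]$ are both bounded by
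$$C_{\eps,w}\,\frac{\one(\eps E(p)\leq|l|\leq\Lambda)}{E(p)|l|^2}.$$
The integral of the square of this function is at most $C_{\eps,w}\log(\Lambda/\eps)\leq C_{\eps,w}/h$. The second bound follows.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.} The Fourier transform of the density of $YY^*$ is $\int\langle Y(p),Y(p+k)\rangle\,dp$. Let $c\geq2$, and consider first the region $\Omega=\{|p|\geq cE(k)\}$. There $E(p+tk)\geq(c-1)|k|$ for $0\leq t\leq1$, and so
$$\Big(\int_\Omega\|Y(p+k)-Y(p)\|_2^2\,dp\Big)^{1/2}\leq2\|Y-Y^\sharp\|_2+\frac{\|E\nabla_pY^\sharp\|_2}{c-1}.$$
Outside $\Omega$, at least one of $p$ and $p+k$ belongs to the shell $\{|k|/2\leq|p|\leq(c+1)E(k)\}$. This shell corresponds to an interval $I$ whose length is bounded uniformly in $k$. It also contains $\{|p|>|k|\}\setminus\Omega$. Consequently
$$\Big|\int\langle Y(p),Y(p+k)\rangle dp-\|\one(|p|>|k|)Y\|_2^2\Big|\leq\|Y\|_2\Big(2\eta h^{-1/2}+\frac{C_\eta h^{-1/2}}{c-1}+3\|\one_IY\|_2\Big).$$
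We multiply by $h$ and let $h\to0$, then $c\to\infty$, then $\eta\to0$. Subtracting the same relation for $Y_-$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weyl}]
We compare $H-e$ with a direct sum of Coulomb problems.

\smallskip\noindent\textbf{Step 1.} \emph{Reduction.} Let $O(p)$ be the unitary rotation, in the plane of the anticommuting matrices $S_0(p)$ and $\beta$, such that $O^*D^0O=ES_0$. It satisfies $|O(p)-1|\leq C/|p|$. Put $J=|D^0-e|^{-1/2}O$. For $|p|>a\geq1$, we have
$$J^*(D^0-e)J=S_0,\qquad\big||p|^{1/2}J(p)-1\big|\leq C\lambda/|p|.$$
By (I1), $\ind(H-e)=\ind\cT$, where $\cT=\theta(S_0-J^*VJ)\theta$.

Consider a step function $\zeta$ with values $\zeta_i$ on the intervals of a partition $\tau=\tau_0<\dots<\tau_m=\tau_\Lambda$, such that $|\zeta_i|\leq\|v\|_{L^\infty}$. Let $\Sigma_i$ be the shell $\tau_{i-1}/h<s\leq\tau_i/h$, except that the last one ends at $s=L$. Let $A_i$ be the operator of Proposition \ref{prop:coul} on $\Sigma_i$, and set
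$$\cT'=\bigoplus_{i=1}^m(S_0-\zeta_iA_i).$$

\smallskip\noindent\textbf{Step 2.} \emph{Comparison of $\cT$ and $\cT'$.} We write $l=p-q$. We also write $\zeta(l)=\zeta_i$ if $l\in\Sigma_i$, and $\zeta(l)=0$ outside the shells. For $a<|p|,|q|\leq\Lambda$, the kernel of $\cT'-\cT$ is
$$\frac{\Delta(p,q)}{2\pi^2|l|^2|p|^{1/2}|q|^{1/2}},\qquad|\Delta(p,q)|\leq C|u(l)-\zeta(l)|+\frac{C\lambda}{\min(|p|,|q|)}+C\one_{\mathcal E}(p,q),$$
where $\mathcal E$ is the set on which $p$, $q$ and $l$ are not all in the same shell. We split this kernel into two self-adjoint parts.

On the set $|l|\leq\eps\max(|p|,|q|)$, with $\eps\leq1/4$, the moduli $|p|$ and $|q|$ are comparable and $|\Delta|\leq C(|u(l)|+1)$. The Schur test and \eqref{basic} bound the operator norm of this part by $C\sqrt\eps$.

On the complement we estimate the squared Hilbert-Schmidt norm. For a given $l$, both $|p|$ and $|q|$ are smaller than $|l|/\eps$, so that $\int|p|^{-1}|q|^{-1}dp\leq C|l|/\eps$. By Lemma \ref{lem:comp}, the first term in $\Delta$ contributes at most
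$$\frac C\eps\int_{\eps a}^{2\Lambda}|u-\zeta|^2\,\frac{d|l|}{|l|}\leq\frac C{\eps h}\Big(\|v-\zeta\|_{L^2(\tau,\tau_\Lambda)}^2+o(1)\Big).$$
For the other two terms, we may assume by symmetry that $|q|\leq|p|$. Then $\eps|p|<|l|\leq2|p|$. In the variables $t=\log|p|$ and $t'=\log|q|$, the measure $|l|^{-4}|p|^{-1}|q|^{-1}dp\,dq$ is bounded by $C\eps^{-4}e^{-2(t-t')}dt\,dt'$. The term $\lambda/|q|$ thus contributes at most $C_\eps$. On $\mathcal E$, either an endpoint of a shell separates $t$ from $t'$, or $t$ is within $\log(2/\eps)$ of an endpoint. This term contributes at most $C_\eps m$.

Let $\eta>0$ be small. We choose $\eps$ so that the first part has norm at most $\eta/2$. We then choose $\zeta$, with $\|v-\zeta\|_{L^2(\tau,\tau_\Lambda)}\leq\eta$, so that the second part has squared Hilbert-Schmidt norm at most $\eta^3/(4h)$ for small $h$. The latter part has at most $\eta/h$ eigenvalues of modulus larger than $\eta/2$. By (I2),
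\begin{equation}\label{bracket}
\ind(\cT'+\eta)-\eta/h\leq\ind\cT\leq\ind(\cT'-\eta)+\eta/h.
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{Counting.} For $\eta\leq1/2$, the operator $A_i^{1/2}(S_0\pm\eta)^{-1}A_i^{1/2}$ differs from $A_i^{1/2}S_0A_i^{1/2}$ by at most $\pi\eta$ in norm. The logarithmic width of $\Sigma_i$ is $(\tau_i-\tau_{i-1}+o(1))/h$. Assume that $4\eta\|v\|_{L^\infty}<1$. By (I3) and Proposition \ref{prop:coul}, every limit point of $h\ind(S_0\pm\eta-\zeta_iA_i)$ lies between
$$(\tau_i-\tau_{i-1})\,\gamma\Big(\frac{\zeta_i}{1+4\eta|\zeta_i|}\Big)\quad\text{and}\quad(\tau_i-\tau_{i-1})\,\gamma\Big(\frac{\zeta_i}{1-4\eta|\zeta_i|}\Big).$$
We sum over $i$, insert the result in \eqref{bracket} and let $\eta\to0$. Since $\gamma$ is uniformly continuous on bounded sets, both bounds tend to $\int_\tau^{\tau_\Lambda}\gamma(v)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ind}]
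Let $F=\one(H<\mu)$ on $\theta\gH_\Lambda$, extended by zero, and let $F^\perp=\theta-F$. Proposition \ref{prop:pairs}, applied to $H$ and $F$, gives
\begin{equation}\label{Fbound}
\|FP^0_+\|_2+\|F^\perp P^0_-\|_2\leq Ch^{-1/2}.
\end{equation}
In particular $F-\theta P^0_-\in\gS_2$. The letters $P$ and $Y_\pm$ again refer to the solution of \eqref{scf}. We introduce
$$X_+=F^\perp P^{1/2},\qquad X_-=F(1-P)^{1/2}.$$
These operators have norm at most $1$. They are Hilbert-Schmidt, since for instance $X_+=F^\perp Y_++F^\perp P^0_-P^{1/2}$. Writing $\theta Q\theta=(F-\theta P^0_-)+(\theta P\theta-F)$ and using (I4), we obtain
$$n(a)=\ind(H-\mu)+\|X_+\|_2^2-\|X_-\|_2^2.$$
It remains to show that $\|X_\pm\|_2^2=o(1/h)$. The two cases are symmetric and we treat $X_+$.

Let $\theta'=\one(|p|\leq a)$. As $D^0$ commutes with $\theta$, we have
$$(H-\mu)X_++X_+(\mu-D)=F^\perp V\theta'P^{1/2}=:\Xi.$$
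Here $H-\mu\geq0$ on the range of $F^\perp$, and $\mu-D\geq0$ on the range of $P$. Left multiplication by $(H-\mu)_+$ and right multiplication by $(\mu-D)_+$ are commuting non-negative operators on $\gS_2$. Hence $\|(H-\mu)X_+\|_2\leq\|\Xi\|_2$.

To estimate $\Xi$, we write $V=(K_\eps+K'_\eps)^*E$. The operator $\Gamma=\theta'E/\lambda$ is a contraction which commutes with $P^0_\pm$, and
\begin{multline*}
\lambda^{-1}\Xi=F^\perp K_\eps^*\Gamma P^{1/2}+F^\perp K'^*_\eps\Gamma Y_+\\+(F^\perp P^0_-)K'^*_\eps P^0_-\Gamma P^{1/2}+F^\perp(P^0_+K'^*_\eps P^0_-)\Gamma P^{1/2}.
\end{multline*}
By \eqref{Kc}, the first term has Hilbert-Schmidt norm at most $C_\eps$. By \eqref{Ka}, \eqref{apriori} and \eqref{Fbound}, each of the others has Hilbert-Schmidt norm at most $C(\sqrt\eps\,h^{-1/2}+1)$. Since $\eps$ is arbitrary, $\lambda^{-2}\|\Xi\|_2^2=o(1/h)$. Finally, for $\lambda\geq4$,
\begin{align*}
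\|X_+\|_2^2&\leq\rank\one\big(|H-\mu|<\lambda/4\big)+16\lambda^{-2}\|(H-\mu)X_+\|_2^2\\
&\leq\ind(H-\lambda/2)-\ind(H+\lambda/2)+o(1/h).
\end{align*}
By Lemma \ref{lem:weyl}, the two indices have the same asymptotics. The right side is therefore $o(1/h)$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:flow}}\label{sec:end}

It remains to establish the a priori bound assumed in Section \ref{sec:cond}.

\begin{lemma}\label{lem:boot}
There exists $h_0>0$ such that $\cM(u)\leq3/\eps_0^2$ for $h\leq h_0$ and for all parameters as in Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
Fix $\alpha$, $\Lambda$ and $R$. Let $\rho$ and $\rho'$ be the densities associated with two charges $Z$ and $Z'$. Adding the first-order optimality conditions for the two convex problems \eqref{energy}, we get
$$\|\rho-\rho'\|_\cC^2\leq\langle\nu_\Lambda-\nu'_\Lambda,\rho-\rho'\rangle_\cC.$$
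The corresponding running charges thus satisfy
$$\cM(u-u')\leq\cN(u-u')\leq C\alpha\|\nu_\Lambda-\nu'_\Lambda\|_\cC.$$
So $\cM(u)$ is a continuous function of $Z$. It vanishes at $Z=0$, where $Q=0$ is a solution.

If the lemma were false, there would be a sequence with $h\to0$ and $\cM(u)>3/\eps_0^2$. Decreasing $Z$ in each term, we could arrange that $\cM(u)=3/\eps_0^2$. A subsequence would be admissible, and Proposition \ref{prop:cond} would give $\limsup\cM(u)\leq2/\eps_0^2$. This is a contradiction.
\end{proof}

Theorem \ref{thm:flow} follows from Lemma \ref{lem:boot} and Proposition \ref{prop:cond}. Evaluating its last assertion at $\tau=0$, we find that
$$h(Z-N)\longrightarrow u_\infty(0)=G^{-1}\Big((1-b\tau_R)\,G\Big(\frac z{1-b\tau_R}\Big)\Big)$$
along every admissible sequence. The main term in \eqref{main} is a continuous function of $(hZ,Z_R)\in[0,1/\eps_0]\times[\eps_0,1]$. Since every sequence with $h\to0$ has an admissible subsequence, this proves Theorem \ref{thm:main}.\qed

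\appendix
\section{Proof of Proposition \ref{prop:split}}\label{app:split}

Let $l=p-q$. The kernel of $K'_\eps$ is bounded by $|\widehat W(l)|/E(p)$ and supported in $|l|\leq2\eps E(p)$. On this set $E(p)/2\leq E(q)\leq3E(p)/2$. By \eqref{basic}, the integrals of the kernel in either variable are at most $C\sqrt\eps\,\cM$. The Schur test gives the first bound in \eqref{Ka}. For the second one, \eqref{proj} yields
\begin{align*}
\|P^0_\pm K'_\eps P^0_\mp\|_2^2&\leq C\int|\widehat W(l)|^2|l|^2\int_{2\eps E(p)\geq|l|}\frac{dp}{E(p)^4}\,dl\\
&\leq C\int_0^\infty|u_W|^2\min\Big(1,\frac\eps{|l|}\Big)\,d|l|\leq C(\cM^2+\eps\cN^2),
\end{align*}
where we have treated $|l|\leq1$ and $|l|>1$ separately.

The kernel of $K_\eps$ is supported in $|l|\geq\eps E(p)\geq\eps$. Since $\int_{|p|\leq a}E^{-2}dp\leq4\pi a$, integrating first in $p$ gives
$$\|K_\eps\|_2^2\leq\frac C\eps\int_\eps^\infty|u_W|^2\frac{d|l|}{|l|}\leq\frac C{\eps^2}\,\cN^2.$$
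Integrating first in $l$ and using \eqref{basic} gives
$$\|\one_IK_\eps\|_2^2\leq C_\eps\cM^2\int_{\arsinh|p|\in I}\frac{dp}{E(p)^3}\leq C_\eps\cM^2|I|.$$
This proves \eqref{Kb}.

Finally, if $|p|\leq a<|q|$ on the support of $K_\eps$, then $E(a)\leq E(p)+|l|\leq2|l|/\eps$. By \eqref{basic}, the square of the left side of \eqref{Kc} is at most
$$\int_{|p|\leq a}\frac{dp}{E(p)^2}\int_{|l|\geq\eps E(a)/2}|\widehat W(l)|^2dl\leq C_\eps\cM^2.$$
This concludes the proof.\qed

\section{Proof of Proposition \ref{prop:coul}}\label{app:coul}

We use the partial wave decomposition and the moment method of Kac, Murdock and Szeg\H o \cite{KMS}. By dilation invariance we may take $t=0$. The operator $A$ is compact, because the shell is bounded away from $0$ and $\infty$ and because $|x|^{-1}$ is the sum of an $L^2$ function and an arbitrarily small bounded function.

On scalar functions of orbital momentum $j$, and in the variable $y=\log|p|$, the operator $|p|^{-1/2}|x|^{-1}|p|^{-1/2}$ is the convolution by $q_j(y)=\pi^{-1}Q_j(\cosh y)$. Here $Q_j$ is the Legendre function of the second kind. The function $q_j$ is positive and belongs to $L^1(\R)\cap L^2(\R)$. Its Fourier transform is
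$$\omega_j(\xi)=\frac12\left|\frac{\Gamma\big((j+1+i\xi)/2\big)}{\Gamma\big((j+2+i\xi)/2\big)}\right|^2\leq\omega_j(0)\leq\frac\pi2,$$
see \cite{Yaf}. In particular $0\leq A\leq\pi/2$. The functional equation of the Gamma function gives
\begin{equation}\label{prod}
\omega_{\kappa-1}(\xi)\,\omega_\kappa(\xi)=\frac1{\kappa^2+\xi^2}.
\end{equation}
Let $A^{(j)}$ be the compression of the convolution by $q_j$ to $L^2(0,\ell)$.

Up to a constant unitary matrix, $S_0=(\boldsymbol\sigma\cdot p/|p|)\oplus(-\boldsymbol\sigma\cdot p/|p|)$. The space $L^2(\mathbb S^2,\C^2)$ is the orthogonal sum, over $\kappa\geq1$, of $2\kappa$ planes. Each plane is spanned by two spinor harmonics of orbital momenta $\kappa-1$ and $\kappa$, which are exchanged by $\boldsymbol\sigma\cdot p/|p|$ \cite[Section 4.6]{Tha}. The nonzero eigenvalues of $A^{1/2}S_0A^{1/2}$ are therefore the numbers $\pm\sqrt x$, each repeated $4\kappa$ times, where $x$ runs over the nonzero eigenvalues of
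$$C_\kappa=(A^{(\kappa-1)})^{1/2}A^{(\kappa)}(A^{(\kappa-1)})^{1/2},\qquad\kappa\geq1.$$
By \eqref{prod}, $0\leq C_\kappa\leq\kappa^{-2}$. Only the finitely many $\kappa<\zeta$ can thus produce an eigenvalue larger than $1/\zeta$.

For an integer $d\geq1$, the trace of $C_\kappa^d$ is the integral over $(0,\ell)^{2d}$ of a cyclic product of the kernels $q_{\kappa-1}$ and $q_\kappa$. We take as variables one point and $2d-1$ successive differences. For given differences, the proportion of admissible positions of the point increases to $1$ as $\ell\to\infty$. By monotone convergence and \eqref{prod},
$$\lim_{\ell\to\infty}\frac{\tr C_\kappa^d}\ell=(q_{\kappa-1}*q_\kappa)^{*d}(0)=\frac1{2\pi}\int_\R\frac{d\xi}{(\kappa^2+\xi^2)^d}.$$
The measures $\ell^{-1}\sum_xx\,\delta_x$ on $[0,1]$, where $x$ runs over the eigenvalues of $C_\kappa$, therefore converge weakly. Their limit is the image of $(2\pi)^{-1}(\kappa^2+\xi^2)^{-1}d\xi$ under $\xi\mapsto(\kappa^2+\xi^2)^{-1}$, which has no atom. Hence the number of eigenvalues of $C_\kappa$ larger than $\zeta^{-2}$ is
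$$\frac\ell{2\pi}\,\big|\{\xi:\kappa^2+\xi^2<\zeta^2\}\big|+o(\ell)=\frac\ell\pi\sqrt{(\zeta^2-\kappa^2)_+}+o(\ell).$$
Summing over $\kappa$ with the multiplicity $4\kappa$ gives $\ell\gamma(\zeta)+o(\ell)$.\qed

\end{document}
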